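\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathsf d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Log}{\mathcal L\mathrm{og}}
\newcommand{\Pow}{\mathcal P\mathrm{ow}}

\title[Lebesgue spectrum for area-preserving flows]{Lebesgue spectrum for smooth area-preserving flows with saddle loops or degenerate saddles in any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

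\begin{abstract}
Typical minimal locally Hamiltonian flows with simple saddles are known to have singular spectrum. We determine the spectrum in the other generic class, that of flows with saddle loops homologous to zero. In any genus, their minimal components typically have countable Lebesgue spectrum. This includes Arnold flows on the torus. The same holds for components with a degenerate saddle of any multiplicity.

More generally, over almost every interval exchange transformation, every special flow with asymmetric logarithmic singularities, or with power singularities of any exponent in $(0,1)$, has countable Lebesgue spectrum. The proof uses a criterion based on the oscillation of spectral measures at small scales. In the logarithmic case the key ingredient is a delocalization estimate for twisted Birkhoff sums.
\end{abstract}

\maketitle

A smooth area-preserving flow on a closed surface is \emph{locally Hamiltonian}, and the surface splits into regions filled by periodic orbits and finitely many \emph{minimal components}. It is well understood which of these components are typically mixing (see \S\ref{sec:history}). This paper concerns their spectral type.

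Chaika, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{CFKU} proved that the spectrum is typically singular in genus two when there are two isomorphic simple saddles. Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} extended this to typical minimal flows with simple saddles in every genus. That settles one of the two open classes of flows with non-degenerate fixed points. The other class consists of the flows with saddle loops homologous to zero. Fayad and Krikorian \cite[Question 35]{FK} asked whether their spectrum is singular as well. The problem is also raised in \cite{CFKU}, and \cite[\S1.2]{FKU} reports that no case of it is known. For degenerate fixed points, Fayad, Forni and Kanigowski \cite{FFK} obtained countable Lebesgue spectrum on the torus with one sufficiently strong stopping point. Higher genus and weaker singularities are listed as open in \cite{FKU}.

We solve both problems. In each case the spectrum is countable Lebesgue, so the question of Fayad and Krikorian has a negative answer.

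\section{Main results}

\subsection{The spectrum of locally Hamiltonian flows}
Let $M$ be a closed, connected, orientable surface of genus at least one. We consider locally Hamiltonian flows whose fixed points are non-degenerate centres and saddles of multiplicities $k\ge2$. A saddle is \emph{simple} if $k=2$ and \emph{degenerate} otherwise. The word \emph{typical} refers to the Katok fundamental class, as in \cite{CFKU,FKU}. A minimal component with only simple saddles has an \emph{asymmetry}, which is a signed sum over the saddle loops in its boundary. These notions are defined in \S\ref{sec:def}.

A flow has \emph{countable Lebesgue spectrum} if its Koopman representation on functions of mean zero is isomorphic to the sum of infinitely many copies of the regular representation of $\R$.

\begin{thm}\label{thm:main}
For a typical locally Hamiltonian flow on $M$, a minimal component has countable Lebesgue spectrum if it contains a degenerate saddle, or if its saddles are simple and its asymmetry is non-zero.
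\end{thm}

Together with \cite{FKU}, this extends the main theorem of \cite{CFKU} to a classification.

\begin{cor}\label{cor:main}
Among the locally Hamiltonian flows on $M$ whose fixed points exist and are non-degenerate, there is an open and dense set in which the typical flow satisfies the following.
\begin{itemize}
\item[(i)] If it has no saddle loop homologous to zero, its spectrum is purely singular.
\item[(ii)] Otherwise, each of its minimal components has countable Lebesgue spectrum.
\end{itemize}
\end{cor}

Part (i) is \cite[Theorem 1]{FKU} and is not reproved here. We do not treat the non-generic components which have a boundary, only simple saddles and zero asymmetry. Their roof functions are symmetric, which is the setting of \cite{FKU}.

\subsection{Special flows over interval exchange transformations}
Let $T$ be an interval exchange transformation (IET) of $I=[0,1)$ with an irreducible permutation and endpoints $0=\beta_0<\dots<\beta_d=1$. \emph{Almost every IET} means every irreducible permutation and Lebesgue almost every choice of lengths. We write $S_kF$ for the Birkhoff sums of $F$, with the usual extension to $k<0$. Roof functions always satisfy $\inf f>0$.

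We write $f\in\Log$ if $f=f_p+g$, where $g$ has bounded variation and
\[
f_p(x)=-C_i^+\log(x-\beta_i)-C_{i+1}^-\log(\beta_{i+1}-x)\quad\text{on }(\beta_i,\beta_{i+1}),\qquad C_i^\pm\ge0 .
\]
The roof is \emph{asymmetric} if $C^+:=\sum C_i^+$ differs from $C^-:=\sum C_i^-$.

For $0<\gamma<1$ we write $f\in\Pow_\gamma$ if $f$ is $C^2$ on each $(\beta_i,\beta_{i+1})$ and there are $c,C>0$ such that
\[
-C\le f''(x)\le C\max_i|x-\beta_i|^{-2-\gamma}\quad\text{everywhere,}
\]
and $f''(x)\ge c|x-\beta_i|^{-2-\gamma}$ on a one-sided neighbourhood of some $\beta_i$.

\begin{thm}\label{thm:sf}
For almost every IET $T$, the special flow $(T^f_t)$ has countable Lebesgue spectrum
\begin{itemize}
\item[(i)] for every asymmetric $f\in\Log$;
\item[(ii)] for every $0<\gamma<1$ and every $f\in\Pow_\gamma$.
\end{itemize}
\end{thm}

The full measure set does not depend on $f$, and the case $d=2$ covers rotations. Asymmetry cannot be dropped from (i), by \cite[Theorem 1.2]{CFKU}. Nor can ``almost every'' be dropped, since there are non-mixing flows with asymmetric roofs \cite{FKZ}.

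\subsection{Good scales}
The next statement lists all we need about the base. Throughout the paper $m$ is a large integer and
\[
\ell=\log m,\qquad Z=e^{\ell^3},\qquad K_j=\exp(\ell^{j/20})\quad(1\le j\le5).
\]
Each term of the list $\ell,K_1,\dots,K_5,m,Z,2^m$ eventually exceeds every fixed power of the preceding term.

\begin{prop}\label{prop:good}
Almost every $T$ is ergodic, satisfies the Keane condition, and admits a constant $C_*$ and an infinite set of powers of two, called \emph{good scales}, with the following properties. For each good scale $n$:
\begin{itemize}
\item[(G1)] distinct points of $\{T^j\beta_i:|j|\le 2n,\ i<d\}\cup\{1\}$ are at least $1/(C_*n)$ apart;
\item[(G2)] an orbit segment of length $n/4$ meets every interval of length $C_*/n$, and an orbit segment of length $n$ has at most $C_*$ points in any interval of length $1/n$;
\item[(G3)] there is an interval of length $1/(C_*n)$ whose return times are at least $n/C_*$.
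\end{itemize}
For all large $m$:
\begin{itemize}
\item[(G4)] every interval $[q,m^{C_*}q]$ with $1\le q\le m2^m$ contains a good scale;
\item[(G5)] $\big|S_k1_J-k|J|\big|\le C_*(m^{-10}k|J|+Z)$ for all intervals $J$ and all $0\le k\le m2^m$.
\end{itemize}
Call $m$ \emph{regular} if every interval $[q,K_1q]$ with $2^m/m\le q\le2^m$ contains a good scale. Then
\begin{itemize}
\item[(G6)] the sum of $\ell^{10}/m$ over the non-regular $m$ is finite.
\end{itemize}
\end{prop}

\subsection{Strategy of the proof}
The known proofs of absolute continuity for shearing flows \cite{FU,FFK} use square-integrable correlations. With logarithmic singularities, correlations can be as large as $1/\log t$ along a sequence of times \cite{LL}, and we do not estimate them. We smooth the spectral measure at scale $2^{-m}$ and measure its oscillation $H_m$ at that scale. If $\sum H_m<\infty$, the measure is absolutely continuous. Conditions of this kind go back to Kakutani \cite{Ka} and Carleson \cite{Ca}. Infinite multiplicity comes from observables supported in thin flow boxes, an idea taken from \cite{FFK}.

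Under an asymmetric logarithmic roof, moving a point by $v$ along the base dilates time along its orbit by about $e^{\lambda v}$, where $|\lambda|\asymp m$ for orbits of length $2^m$. This is the shear of \cite{SK,Ul1,Ra}. Since Lebesgue measure on the base is translation invariant, the smoothed spectral measure is almost dilation invariant. The error comes from a proportion about $1/m$ of the orbits, those which pass very close to a saddle. This gives $H_m\lessapprox1/m$, which just fails to be summable.

These few orbits matter only if their normalized twisted sums concentrate in peaks of height about $m$. We rule this out. A close passage by a logarithmic singularity produces an oscillating phase, and this contracts a Gowers box norm \cite{Go} by a fixed factor at each of many scales. Cancellation accumulated over scales is familiar from \cite{Do,BS}, and the control of suprema over frequencies by such norms from \cite{Bo}. The resulting gain makes $H_m$ summable.

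Under a power roof the shear is not uniform, but it is large. Averaging along short horizontal segments then removes the interaction between distant parts of an orbit.

\subsection{Structure of the paper}
Section~\ref{sec:red} reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:sf}. The criterion is proved in Section~\ref{sec:crit}, and it is verified for the two classes of roofs in Sections~\ref{sec:log} and~\ref{sec:pow}. Section~\ref{sec:good}, which is independent of the others, proves Proposition~\ref{prop:good}.

\section{Locally Hamiltonian flows and reduction to special flows}\label{sec:red}

\subsection{Saddles, measure class and asymmetry}\label{sec:def}
Fix an area form $\omega$. A smooth closed $1$-form $\eta$ defines a flow through $\imath_X\omega=\eta$, and locally $\eta=dH$. A fixed point is a \emph{saddle of multiplicity} $k$ if $H=\operatorname{Im}(x+iy)^k$ in some smooth coordinates. Every non-degenerate saddle has this form with $k=2$.

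Let $\mathrm{Fix}$ be the set of fixed points. A property is \emph{typical} if it holds whenever the periods of $\eta$ on a basis of $H_1(M,\mathrm{Fix};\Z)$ avoid some Lebesgue null set. Typically, the only saddle connections are loops homologous to zero, and such loops form the boundaries of the minimal components.

For a simple saddle $p$, put $c_p=|\det\operatorname{Hess}H(p)|^{-1/2}$, computed in coordinates where $\omega=dx\wedge dy$. The \emph{asymmetry} of a minimal component $M'$ with only simple saddles is $\mathfrak a(M')=\sum\pm c_p$. The sum is over the saddle loops in $\partial M'$, and the sign records whether the flow agrees with the boundary orientation. On an open and dense set of forms with non-degenerate zeros, every minimal component with non-empty boundary has $\mathfrak a\ne0$, see \cite[\S3]{Ra}.

\subsection{Reduction to special flows}
\begin{lem}\label{lem:red}
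Fix a full measure set of IETs. For a typical flow, each minimal component $M'$ is isomorphic to a special flow over an IET in this set. If the saddles in $M'$ are simple, then $f\in\Log$ and $|C^+-C^-|=|\mathfrak a(M')|$. If their largest multiplicity is $k\ge3$, then $f\in\Pow_{1-2/k}$.
\end{lem}

\begin{proof}
The construction is standard, see \cite[\S3]{Ra} and \cite[\S2]{CFKU}. Take a transversal with endpoints on separatrices and parametrize it by $\eta$. The return map is an IET whose lengths are the periods of linearly independent classes in $H_1(M,\mathrm{Fix};\Z)$. There are countably many choices for these classes, so null sets of IETs pull back to null sets of periods.

It remains to describe the return time $f$. In a sector at a saddle $p$ of multiplicity $k$, use the coordinate $\zeta=(x+iy)^k=b+ih$. If $\omega=V\,dx\wedge dy$, with $V>0$ say, the time needed to cross $\{|b|\le b_0\}$ at level $h$ is
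\[
\tau(h)=k^{-2}\int_{-b_0}^{b_0}V\,|\zeta|^{2/k-2}\,db .
\]
We have $|\partial_h^j(V-V(p))|\lesssim|\zeta|^{1/k-j}$ for $j\le2$. Differentiating under the integral gives $\tau''(h)=(c+o(1))|h|^{2/k-3}$ as $h\to0$, with $c>0$. For $k=2$ it also shows that $\tau(h)+c_p\log|h|$ has bounded variation. Near each side of each $\beta_i$, the roof is a finite sum of such passage times and a smooth function. This gives the two classes.

A simple saddle without a loop contributes equally to $C^+$ and $C^-$. At a saddle with a loop, the orbits which follow the loop pass the saddle twice, and the orbits on the other side pass it once. This gives the formula for $C^+-C^-$.
\end{proof}

\subsection{Previous results on mixing and spectrum}\label{sec:history}
Kochergin \cite{Ko} proved mixing for power singularities. For asymmetric logarithmic singularities, mixing was conjectured by Arnold \cite{Ar}. It was proved by Sinai and Khanin \cite{SK} over typical rotations, and by Ulcigrai \cite{Ul1} and Ravotti \cite{Ra} over typical IETs. Lebesgue spectrum implies mixing, so Theorem~\ref{thm:sf}(i) strengthens these three results. In the symmetric case typical flows are not mixing \cite{Ul2}, and singularity of the spectrum was first obtained over rotations by Fr\k{a}czek and Lema\'nczyk \cite{FL}. The result of \cite{FFK} concerns rotations and exponents $\gamma$ close to $1$.

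\section{A criterion for Lebesgue spectrum in special flows}\label{sec:crit}

From now on $T$ satisfies Proposition~\ref{prop:good}, and $f$ belongs to $\Log$ or $\Pow_\gamma$. Put $t_k=S_kf$, $\bar f=\int f$ and $c_0=\inf f$. Translations of $I$ are taken modulo one.

\subsection{Spectral measures and twisted sums}
A \emph{test function} is $\varphi=|J|^{-1/2}1_J$, where $J\subset I$ is an interval. It has \emph{type} $(D,n_*)$, with $n_*\ge1$, if
\begin{equation}\label{eq:type}
S_k(\varphi^2)\le D(k+n_*)\quad\text{everywhere, for all }k\ge0 .
\end{equation}
This forces $|J|\ge1/(2Dn_*)$. Every test function has type $(|J|^{-1},1)$.

The letter $\Sigma$ denotes a compact interval in $(0,\infty)$. Implicit constants, and the meaning of ``$m$ large'', may depend on $T,f,D,\Sigma$, but not on $\varphi$ or $n_*$. All estimates are proved for every $\Sigma$, so we enlarge $\Sigma$ freely when quoting an earlier one. We write $\|\cdot\|$ for the norm of $L^1(\Sigma)$, and $O_1(\epsilon)$ for a function whose norm is $O(\epsilon)$.

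For $z=s+iy$ with $y\ge 0$, define the twisted sums
\[
A_n(x,z)=\sum_{0\le k<n}\varphi(T^kx)e^{izt_k(x)},\qquad R=A_\infty\quad(y>0).
\]
For $y>0$ let
\begin{equation}\label{eq:u}
u(z)=\sum_{k\in\Z}\int_I\varphi\cdot\varphi\circ T^k\,e^{ist_k-y|t_k|}\,dx=\int_I\big(1-e^{-2yf(T^{-1}x)}\big)|R(x,z)|^2\,dx .
\end{equation}
To check the second equality, note that $u=2\operatorname{Re}\int R\varphi-1$, and integrate the squared modulus of the identity $R-\varphi=e^{izf}R\circ T$.

So $u$ is positive and harmonic, and $u\lesssim1$ for $y\ge1$. Hence $u(\cdot+iy)=\nu*P_y$, where $P_y$ is the Poisson kernel and $\nu$ is an even positive measure giving mass $O(1)$ to every unit interval. Let $\psi\in L^2[0,c_0]$ and $F(x,r)=\varphi(x)\psi(r)$. Then
\[
\langle F\circ T_t^f,F\rangle=\sum_{k\in\Z}\int_I\varphi\cdot\varphi\circ T^k\int\psi(r+t-t_k)\overline{\psi(r)}\,dr\,dx ,
\]
so the spectral measure of $F$ is
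\begin{equation}\label{eq:sigma}
\sigma_F=\tfrac1{2\pi}|\widehat\psi|^2\,\nu .
\end{equation}

Put $u_m=\nu*P_{2^{-m}}$ and $L=L_m=\lceil2^m\ell^2\rceil$, and define the \emph{oscillation}
\[
H_m=\int_\Sigma\int_\R P_{2^{-m}}(s-s')\Big(\sqrt{u_m(s')}-\sqrt{u_m(s)}\Big)^2ds'\,ds .
\]
From now on $y=2^{-m}$, and $u^\kappa(s)=u(se^\kappa)$. We have $u_{m-1}=u_m*P_y$. Substituting $s'=se^\kappa$ gives
\begin{equation}\label{eq:dil}
\begin{aligned}
H_m&\lesssim y+\int_{-1}^1P_y(\kappa)\,\big\|(\sqrt{u_m^\kappa}-\sqrt{u_m})^2\big\|\,d\kappa,\\
H_m+\|u_{m-1}-u_m\|&\lesssim y+\int_{-1}^1P_y(\kappa)\,\|u_m^\kappa-u_m\|\,d\kappa .
\end{aligned}
\end{equation}

We use the following form of Plancherel's inequality repeatedly. If $\tau_{k+1}-\tau_k\ge c_0/2$ and $|\epsilon_k|\le\epsilon\lesssim1$, then
\begin{equation}\label{eq:Pl}
\int_\Sigma\Big|\sum c_ke^{is\tau_k}\Big|^2ds\lesssim\sum|c_k|^2,\qquad
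\int_\Sigma\Big|\sum c_k(e^{is\epsilon_k}-1)e^{is\tau_k}\Big|^2ds\lesssim\epsilon^2\sum|c_k|^2 .
\end{equation}
For the first bound, majorize $1_\Sigma$ by a function whose Fourier transform is supported near $0$. This bound is uniform over unit intervals of $\R$. For the second, expand $e^{is\epsilon_k}$ in a power series.

Finally, set
\[
a(x,s)=\sqrt y\,A_L(x,s+iy),\qquad w=y^{-1}\big(1-e^{-2yf\circ T^{-1}}\big).
\]
Then $1\lesssim w\le2f\circ T^{-1}$, and $\int|w(x+v)-w(x)|\,dx\lesssim|v|^c$ for some $c>0$. Suppose that $n_*\le L$. By \eqref{eq:type}, the squared coefficients of $R-A_L$ sum to $O(Le^{-c\ell^2})$. So \eqref{eq:u} and \eqref{eq:Pl} give
\begin{equation}\label{eq:rep}
\int_\Sigma|a(x,s)|^2ds\lesssim\ell^2\quad\text{for all }x,\qquad u_m=\int_Iw\,|a|^2\,dx+O_1(m^{-10}).
\end{equation}
Also $A_n=R-e^{izt_n}R\circ T^n$, whence
\begin{equation}\label{eq:AR}
\int_I|A_n(x,s+iy)|^2dx\lesssim u_m(s)/y\quad\text{for all }n\text{ and }s .
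\end{equation}

\subsection{The criterion}
\begin{thm}\label{thm:crit}
Suppose that for each $D$ and $\Sigma$ there are a summable sequence $(\epsilon_m)$ and a sequence $\epsilon_m'=o(1/\log m)$ such that, for large $m$ and every test function of type $(D,n_*)$,
\[
H_m\le\epsilon'_m\quad\text{if }n_*\le L_m,\qquad H_m\le\epsilon_m\quad\text{if }n_*\le2^m/m^4 .
\]
Then $(T^f_t)$ has countable Lebesgue spectrum.
\end{thm}

\begin{proof}
\emph{Step 1 (convex functionals).} Let $\Phi$ be convex on $[0,\infty)$, with $0\le\Phi(u)\le1+u$, $|\Phi'|\le1$ and $u\Phi''(u)\le2$. Then
\[
\Phi(u')-\Phi(u)-\Phi'(u)(u'-u)\lesssim(\sqrt{u'}-\sqrt u)^2 .
\]
This follows from the bound on $\Phi''$ if $1/4\le u'/u\le4$, and from the bound on $\Phi'$ otherwise. Take $u=u_m(s)$ and $u'=u_m(s')$, and integrate against $P_y(s-s')$. By convexity, $\Phi(u_{m-1}(s))\ge\Phi(u)+\Phi'(u)(u_{m-1}(s)-u)$. Therefore
\[
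\big(P_y*\Phi(u_m)\big)(s)-\Phi(u_{m-1}(s))\lesssim\int P_y(s-s')\big(\sqrt{u_m(s')}-\sqrt{u_m(s)}\big)^2ds' .
\]
Fix a Lipschitz function $0\le\chi\le1$ supported in $\Sigma$. Since $|\chi*P_y-\chi|(s)\lesssim my/(1+s^2)$, integrating against $\chi$ and summing over $m$ gives
\begin{equation}\label{eq:Phi}
\sup_{m\ge m_0}\int\chi\,\Phi(u_m)\le\int\chi\,\Phi(u_{m_0})+C\sum_{m>m_0}(H_m+m2^{-m}),
\end{equation}
where $C$ does not depend on $\Phi$.

\emph{Step 2 (absolute continuity).} Fix $\varphi$, so that $\sum H_m<\infty$. The function $\Phi_A(u)=u-A\log(1+u/A)$ is admissible in Step 1. It is at least $u/2$ for $u\ge3A$, and it tends to $0$ locally uniformly as $A\to\infty$. In \eqref{eq:Phi} let $A\to\infty$ and then $m_0\to\infty$. This shows that the sequence $(\chi u_m)$ is uniformly integrable. Hence $\nu$ is absolutely continuous on $(0,\infty)$, and by symmetry on $\R\setminus\{0\}$.

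The functions $F$ in \eqref{eq:sigma} and their images under the flow span $L^2$. By ergodicity, the spectrum on functions of mean zero is absolutely continuous.

\emph{Step 3 (type and multiplicity).} Fix $r\ge1$. For a good scale $n_*$, cut the interval from (G3) into $r$ equal intervals $J_1,\dots,J_r$. Let $J$ be a union of consecutive $J_i$. Its test function has type $(rC_*^2,n_*)$.

Let $m_0$ be the least integer with $n_*\le2^{m_0}\log m_0$, and let $n_*\to\infty$. Then $2^{-m_0}n_*\to\infty$. By \eqref{eq:u} and (G3),
\[
|u_{m_0}-1|\le2\sum_{j\ge1}\exp(-c_0j2^{-m_0}n_*/C_*)\longrightarrow0 .
\]
Only $O(\log m_0)$ integers $m>m_0$ fail the condition $n_*\le2^m/m^4$, so $\sum_{m>m_0}H_m\to0$. Apply \eqref{eq:Phi} with $\Phi(u)=\sqrt{1+(u-1)^2}-1$ and use Fatou's lemma. It follows that the density of $\nu$ tends to $1$ in measure on compact subsets of $(0,\infty)$.

Let $F_i=|J_i|^{-1/2}1_{J_i}\otimes\psi$ with $\psi\neq0$, so that $\widehat\psi\ne0$ almost everywhere. Let $\Gamma(s)$ be the matrix of densities of the cross-spectral measures of $F_1,\dots,F_r$, divided by $|\widehat\psi(s)|^2/2\pi$. We have shown that $\sum_{p\le i,j\le q}\Gamma_{ij}\to q-p+1$ in measure, for all $p\le q$. These sums determine $\operatorname{Re}\Gamma$, so $\Gamma+\overline\Gamma\to2\,\mathrm{Id}$ in measure. Hence $\operatorname{rank}\Gamma\ge r/2$ outside a set whose measure tends to zero.

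In the direct integral decomposition of the Koopman representation, $\Gamma(s)$ is a Gram matrix of vectors in the fibre over $s$. So the fibre has dimension at least $r/2$ for Lebesgue almost every $s>0$. Complex conjugation gives the same for $s<0$. As $r$ is arbitrary, the proof is complete.
\end{proof}

\section{Asymmetric logarithmic singularities}\label{sec:log}

Let $f=f_p+g\in\Log$ be asymmetric. The reflection $x\mapsto1-x$ preserves the measure class on IETs and exchanges $C^+$ with $C^-$. We may therefore assume that $C^+>0$. Let $\dd(x)$ be the distance from $x$ to the set formed by the $\beta_i$ and the endpoints of $J$.

\subsection{Shear as a dilation of frequency}
Put $\rho=Z^2y$. Let $f_\rho$ be obtained from $f_p$ by replacing each $\log r$ with $\log\max(r,\rho)$, and set
\[
\lambda=\frac1{\bar f}\int_I f_\rho'=\frac{C^--C^+}{\bar f}\log\frac1\rho+O(1).
\]
By asymmetry, $|\lambda|\asymp m$. For $y/m^2\le\delta\le my$ define
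\[
\varpi_\delta(x)=\min\Big(1,\frac\delta{\dd(x)}\Big)1_{\{\dd(x)\le2\rho\}}+\Var_{[x-\delta,x+\delta]}g,\qquad\Delta_{n,\delta}=m^{-5}+S_n\varpi_\delta .
\]
Since $\log(\rho/\delta)\lesssim\ell^3$,
\begin{equation}\label{eq:Delta}
\int_I\Delta_{n,\delta}\lesssim m^{-5}+\ell^3n\delta .
\end{equation}

\begin{lem}[Shear]\label{lem:shear}
Let $n\le m2^m$.
\begin{itemize}
\item[(a)] If $\dd(T^kx)\ge y^2$ for all $0\le k<n$, then $|t_k(x)-k\bar f|\lesssim m^{-8}2^m$ for $0\le k\le n$.
\item[(b)] Let $A(x,z)=\sum_{k<n}c_k\varphi(T^kx)e^{izt_k(x)}$ and $S=\sup_x\sum_{k<n}|c_k|^2\varphi(T^kx)^2$. For all $x$, all $|v|\le\delta$ and all $y',y''\in[0,y]$,
\[
\int_\Sigma\big|A(x+v,se^{-\lambda v}+iy')-A(x,s+iy'')\big|^2ds\lesssim\big(\min(1,\Delta_{n,\delta}(x))+n|y'-y''|\big)^2S .
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) The function $f_\rho+g$ has variation $O(m)$. Write it as a superposition of indicators of intervals. By (G5), its Birkhoff sums deviate from their means by $O(m^{-8}2^m)$. The function $f_p-f_\rho$ has integral $O(\rho)$. By (G5) the orbit visits its support $O(Z^3)$ times, and each visit contributes $O(m)$.

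(b) If $\Delta:=\Delta_{n,\delta}(x)>1/2$, use the first bound in \eqref{eq:Pl}. Otherwise $\dd(T^kx)\ge2\delta$ for $k<n$. Then $T^k$ is a translation on $[x-\delta,x+\delta]$, the function $\varphi\circ T^k$ is constant there, and (a) applies.

The identity $r^{-1}1_{\{r>\rho\}}=\int_\rho^\infty1_{(\rho,t)}(r)\,t^{-2}dt$ and (G5) give
\[
|S_kf_\rho'-k\lambda\bar f|\lesssim m^{-10}k\int|f'_\rho|+Z/\rho\lesssim m^{-8}2^m .
\]
The increment of $f-f_\rho$ between $T^kx$ and $T^kx+v$ is $O(\varpi_\delta(T^kx))$. Hence
\[
t_k(x+v)=t_k(x)+\lambda vk\bar f+O(\Delta)=e^{\lambda v}t_k(x)+O(\Delta),
\]
where the second equality uses (a) and $|\lambda v|\lesssim m^2y$. It follows that $e^{-\lambda v}t_k(x+v)=t_k(x)+O(\Delta)$, and that $|e^{-y't_k(x+v)}-e^{-y''t_k(x)}|\lesssim\Delta+n|y'-y''|$. Now apply \eqref{eq:Pl}.
\end{proof}

The lemma already gives a bound which is close to summable.

\begin{prop}\label{prop:first}
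If $n_*\le L$, then $H_m\lesssim\ell^{10}/m$. If $n_*\le2^m/m^4$, then
\[
\|u_{m'}-u_m\|+\|u_m^\kappa-u_m\|\lesssim\ell^{11}/m\qquad\text{for }m-3\ell\le m'\le m\text{ and }|\kappa|\le m^2y .
\]
\end{prop}

\begin{proof}
Put $\hat w=\min(w,\ell^2)$, so that $\int(w-\hat w)\lesssim e^{-c\ell^2}$. Let $\kappa=-\lambda v$ with $|v|\le\delta$, and let $\tilde a(x,s)=a(x+v,se^\kappa)$. By \eqref{eq:rep}, translation invariance of $dx$, and Lemma~\ref{lem:shear},
\begin{equation}\label{eq:two}
\begin{gathered}
u_m=\int\hat w|a|^2dx+O_1(m^{-10}),\qquad u_m^\kappa=\int\hat w|\tilde a|^2dx+O_1(m^{-10}),\\
\int_\Sigma|\tilde a-a|^2ds\lesssim\ell^2\min(1,\Delta_{L,\delta}(x))^2 .
\end{gathered}
\end{equation}
If $|\kappa|\le y$, we can take $\delta\asymp y/m$. Then Cauchy--Schwarz in $s$ and \eqref{eq:Delta} give $\|u_m^\kappa-u_m\|\lesssim\ell^9/m$. By telescoping,
\begin{equation}\label{eq:lin}
\|u_m^\kappa-u_m\|\lesssim\min\big(1,(1+2^m|\kappa|)\ell^9/m\big)\qquad(|\kappa|\le1).
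\end{equation}
Now \eqref{eq:dil} gives $H_m+\|u_{m-1}-u_m\|\lesssim\ell^{10}/m$.

If $n_*\le2^m/m^4$, this bound holds at every level between $m-3\ell$ and $m$. Summing it gives the estimate for $u_{m'}-u_m$. For $|\kappa|\le m^2y$, replace $u_m$ by $u_{m'}$ with $m'=\lceil m-3\ell\rceil$, and apply \eqref{eq:lin} at level $m'$, noting that $2^{m'}|\kappa|\lesssim1$.
\end{proof}

\emph{In the rest of this section $m$ is regular, $n_*\le2^m/m^4$, and $\xi_0=\sqrt m\,y$.}

\subsection{Cancellations from close passages}
The next estimate improves on Plancherel's inequality by the factor $K_5^{-1/48}$.

\begin{prop}[Maximal estimate]\label{prop:max}
If $n$ is a power of two and $2^m/K_5\le n\le2^m$, then
\[
\int_I\int_\Sigma\sup_{|\xi|\le\xi_0}|A_n(x,s+\xi)|^2\,ds\,dx\lesssim n^2\xi_0K_5^{-1/48}.
\]
\end{prop}

\begin{proof}
Write $K=K_5$. Choose a power of two $n_0$ with $n_0\xi_0\asymp K^{-1/48}$. Since $m$ is regular, there are good scales $n_1,\dots,n_p$ such that
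\[
K\le n_{j+1}/n_j\le K^2\quad(0\le j<p),\qquad n_p\le n/K,\qquad p\gtrsim\ell/\log K=\ell^{3/4}.
\]
For a multiple $N$ of $n_0$, let $[N]=\{0,n_0,2n_0,\dots,N-n_0\}$. The symbol $\E$ denotes an average.

\emph{Step 1 (box norms).} Put $b_k(x,s)=n_0^{-1/2}e^{ist_k(x)}A_{n_0}(T^kx,s)$. By \eqref{eq:Pl}, $\int_\Sigma|b_k|^2ds\lesssim1$ for all $x$.

To pass from $L^2$ to $L^4$, let $z^{(r)}=z\min(1,r/|z|)$ for $r>0$. Since $|z^{(r)}-z'^{(r)}|\le\min(|z-z'|,2r)$,
\begin{equation}\label{eq:lift}
\int_0^\infty|z^{(r)}|^4\frac{dr}{r^3}=|z|^2,\qquad\int_0^\infty|z^{(r)}-z'^{(r)}|^4\frac{dr}{r^3}\le4|z-z'|^2 .
\end{equation}
Let $G_k(x)=b_k(x,s)^{(r)}$, which also depends on $(s,r)$. It satisfies
\begin{equation}\label{eq:coc}
G_{h+k}(x)=e^{ist_h(x)}G_k(T^hx).
\end{equation}
Fix a Lipschitz function $0\le\chi\le1$, equal to $1$ on $\Sigma$ and compactly supported in $(0,\infty)$. Let $d\mu=\chi(s)\frac{ds}s\frac{dr}{r^3}$. Then $\int|G_k(x)|^4d\mu\lesssim1$ for all $x$. Define
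\[
\cB_N(x_1,x_2,x_3,x_4)=\underset{j,j',k,k'\in[N]}{\E}G_{j+k}(x_1)\overline{G_{j'+k}(x_2)}\,\overline{G_{j+k'}(x_3)}G_{j'+k'}(x_4),
\]
\[
\cU_N(x)=\cB_N(x,x,x,x)\ge0,\qquad U_N=\iint\cU_N\,d\mu\,dx\lesssim1 .
\]
Two applications of Cauchy--Schwarz give
\begin{equation}\label{eq:GCS}
|\cB_N(x_1,\dots,x_4)|\le\prod_i\cU_N(x_i)^{1/4}\le\frac14\sum_i\cU_N(x_i).
\end{equation}
Let $N=n_j$ and $N'=n_{j+1}$. In Steps 2 and 3 we prove that, for a fixed $c>0$,
\begin{equation}\label{eq:contr}
U_{N'}\le(1-c)U_N+O(K^{-1/8}).
\end{equation}

Write each index in $[N']$ as a multiple of $N$ plus an element of $[N]$. Using \eqref{eq:coc} and the invariance of $dx$ under $T$, we get
\begin{equation}\label{eq:exp}
U_{N'}=\underset{h,h'}\E\iint e^{is\Psi(x)}\cB(x)\,d\mu\,dx,
\end{equation}
where
\[
\Psi=t_{h+h'}-t_h-t_{h'},\qquad\cB(x)=\cB_N(x,T^hx,T^{h'}x,T^{h+h'}x).
\]
Here $h$ and $h'$ are independent, and each is the difference of two independent, uniformly chosen multiples of $N$ in $[0,N')$. By \eqref{eq:GCS}, every term of \eqref{eq:exp} has modulus at most $U_N$. With probability at least $1/64$ we have $h,h'\ge N'/2$. It is therefore enough to obtain a gain for such a pair, which we now fix.

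\emph{Step 2 (an oscillating phase).} Choose $\beta=\beta_i$ with $C_i^+>0$. For $0\le k<N'/4$ let
\[
x_k=T^{-k}\beta,\qquad Y_k=\Big(x_k,\,x_k+\frac1{2C_*N'}\Big),\qquad Y=\bigcup_k Y_k .
\]
By (G1) the intervals $Y_k$ are disjoint, and $T^j$ is a translation on $Y_k$ for $0\le j\le2N'$. Moreover $T^jY_k$ is at distance $\gtrsim1/N'$ from every endpoint of $T$ other than $T^jx_k$. We claim that there is a fixed $c_1>0$ such that
\begin{equation}\label{eq:osc}
\Big|\frac1{|Y_k|}\int_{Y_k}e^{is\Psi}dx\Big|\le1-c_1\qquad(s\in\operatorname{supp}\chi).
\end{equation}

We have $\Psi=\sum_{0\le j<h+h'}\epsilon_jf\circ T^j$, where $|\epsilon_j|\le1$ and $\epsilon_j=-1$ for $j<N'/2$. By the Keane condition, $T^jx_k$ is an endpoint only for $j=k$ and possibly for one of $j=k\pm1$. The corresponding logarithms all occur in $\Psi$ with the same sign. By (G2), the other logarithmic terms have total second derivative $O(N'^2)$ on $Y_k$. By (G2) again, the intervals $T^jY_k$ have bounded overlap, so the terms coming from $g$ have total variation $O(1)$ on $Y_k$. Thus
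\[
s\Psi(x_k+|Y_k|v)=C\log v+bv+\psi(v)\qquad(0<v<1),
\]
where $C$ lies in a fixed compact subset of $(0,\infty)$, $b\in\R$, and $\Var\psi=O(1)$.

Suppose that \eqref{eq:osc} fails for every $c_1$. Then along some sequence of triples $(C,b,\psi)$ the modulus of the integral tends to $1$. By Helly's theorem we may assume that $C$ converges, and that $\psi-\psi(1/2)$ converges pointwise to a function of bounded variation. If $b$ is unbounded, the Riemann--Lebesgue lemma gives a contradiction. Otherwise we obtain a limit triple for which $e^{i(C\log v+bv+\psi(v))}$ is almost everywhere constant. This is impossible, because $bv+\psi(v)$ has a limit as $v\to0$ and $C\ne0$. The claim follows.

\emph{Step 3 (contraction).} Let $\delta=2C_*/N'$ and $\tau_v(x,s,r)=(x+v,se^{-\lambda v},r)$. The map $\tau_v$ preserves $dx\frac{ds}s\frac{dr}{r^3}$. For $|v|\le\delta$ it changes $s$, and hence $\chi$, by $O(m^2y)$.

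Apply Lemma~\ref{lem:shear}(b) with $c_j=n_0^{-1/2}1_{[k,k+n_0)}(j)$, for which $S\lesssim1$. By \eqref{eq:Delta} and \eqref{eq:lift}, for $0\le k<2N$ and $|v|\le\delta$,
\begin{equation}\label{eq:frozen}
\iint|G_k\circ\tau_v-G_k|^4d\mu\,dx\lesssim\int_I\Delta_{3N,\delta}\lesssim K^{-1/2}.
\end{equation}
By H\"older's inequality, $\cU_N\circ\tau_v-\cU_N$ has $L^1(dx\,d\mu)$ norm $O(K^{-1/8})$. The same bound holds for $\cB\circ\tau_v-\cB$ on the set where $x$ and $x+v$ lie in a common $Y_k$, since there $T^h$, $T^{h'}$ and $T^{h+h'}$ commute with the translation by $v$.

Consider $\int_{Y_k}\int e^{is\Psi(x')}\cB(x')\,d\mu\,dx'$. Insert an average over $x\in Y_k$, put $v=x'-x$, and substitute $se^{-\lambda v}$ for $s$. Then replace $\cB\circ\tau_v$ by $\cB$, and replace $se^{-\lambda v}$ by $s$ in $\chi$ and in the exponential. By Lemma~\ref{lem:shear}(a), $|\Psi(x')|\lesssim m^{-8}2^m$ outside a set of measure $O(y)$, so the last replacement costs $O(m^{-6})$. Summing over $k$,
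\[
\int_Y\!\int e^{is\Psi}\cB\,d\mu\,dx=\sum_k\int_{Y_k}\!\int\Big(\frac1{|Y_k|}\int_{Y_k}e^{is\Psi(x')}dx'\Big)\cB(x)\,d\mu\,dx+O(K^{-1/8}).
\]
Use \eqref{eq:osc} on $Y$, and then \eqref{eq:GCS} everywhere. This gives
\[
\Big|\iint e^{is\Psi}\cB\,d\mu\,dx\Big|\le U_N-\frac{c_1}4\int_Y\!\int\cU_N\,d\mu\,dx+O(K^{-1/8}).
\]
By (G2), every interval of length $\delta$ contains some $Y_k$. So the average of $1_Y(x+v)$ over $|v|\le\delta$ is $\gtrsim1$ for every $x$. The almost invariance of $\cU_N$ under $\tau_v$ then gives $\int_Y\int\cU_N\ge c'U_N-O(K^{-1/8})$ with $c'>0$ fixed. This proves \eqref{eq:contr}. Since $(1-c)^p\lesssim K^{-1}$, iteration yields $U_{n_p}\lesssim K^{-1/8}$.

\emph{Step 4 (return to $L^2$).} Put
\[
\cM=\sup_{\theta\in\R}\Big|\underset{k\in[n]}\E e^{ik\theta}b_k\Big|,\qquad\cM_r=\sup_{\theta\in\R}\Big|\underset{k\in[n]}\E e^{ik\theta}G_k\Big|,\qquad B=\underset{k\in[n]}\E|b_k|^2 .
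\]
In $\cM_r$, replace $k$ by $k+j+j'$ and average over $j,j'\in[n_p]$. The error is at most $\frac{n_0}n\sum_{k\in[2n_p]}(|G_k|+|G_{n+k}|)$, which has $L^4$ norm $O(1/K)$. Two applications of Cauchy--Schwarz give $|\E_{j,j'}e^{i(j+j')\theta}G_{j+j'}|^4\le\cU_{n_p}$. Hence
\[
\iint\cM_r^4\,d\mu\,dx\lesssim U_{n_p}+K^{-4}\lesssim K^{-1/8}.
\]
Since $|z-z^{(r)}|\le|z|^2/4r$, we have $\cM_r\ge\cM/2$ for $r\ge B/2\cM$. So $\int_0^\infty\cM_r^4r^{-3}dr\ge\cM^6/8B^2$. By H\"older's inequality on $I\times\Sigma$,
\[
\iint\cM^2\le\Big(\iint\cM^6B^{-2}\Big)^{1/3}\Big(\iint B\Big)^{2/3}\lesssim K^{-1/24}.
\]

Finally,
\[
\frac{\sqrt{n_0}}nA_n(x,s+\xi)=\underset{k\in[n]}\E e^{i\xi t_k(x)}e^{ist_k(x)}b_0(T^kx,s+\xi).
\]
We replace $b_0(\cdot,s+\xi)$ by $b_0(\cdot,s)$, and $e^{i\xi t_k}$ by $e^{i\xi k\bar f}$. The result has modulus at most $\cM$. For the first replacement,
\[
\sup_{|\xi|\le\xi_0}|b_0(x,s+\xi)-b_0(x,s)|^2\le\xi_0\int_{-\xi_0}^{\xi_0}|\partial_sb_0(x,s+\xi)|^2d\xi .
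\]
By \eqref{eq:Pl}, the integral of the right side over $I\times\Sigma$ is $\lesssim\xi_0^2\int t_{n_0}^2\lesssim(n_0\xi_0)^2\asymp K^{-1/24}$. For the second, Lemma~\ref{lem:shear}(a) gives $\xi_0|t_k-k\bar f|\lesssim m^{-7}$ outside a set of measure $O(y)$. So the integral in the statement is $\lesssim n^2n_0^{-1}K^{-1/24}\asymp n^2\xi_0K^{-1/48}$.
\end{proof}

\subsection{Delocalization along every orbit}
Let $\bar u=u_{m'}$ with $m'=m-\lfloor\frac12\log_2m\rfloor$, so that $2^{-m'}\asymp\xi_0$. The next estimate is uniform in $x$. This is essential, because we will apply it on a very small set of orbits.

\begin{prop}[Delocalization]\label{prop:deloc}
For every $x$ whose orbit avoids the endpoints of $T$,
\[
\int_\Sigma\Big(|a(x,s)|^2-\frac m{K_3}\bar u(s)\Big)_+ds\lesssim\frac1{K_3}.
\]
\end{prop}

\begin{proof}
\emph{Step 1 (discarding bad blocks).} There is a good scale in $[2^m/K_1,2^m]$. So, by (G2),
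\begin{equation}\label{eq:mult}
\text{an orbit segment of length $2L$ has $O(K_1^2)$ points in any interval of length $y$.}
\end{equation}
The suprema of $\varpi_y$ over the dyadic intervals of length $y$ sum to $O(\ell^3)$. Hence $S_{2L}\varpi_y\lesssim K_1^3$.

Take a power of two $n\asymp2^m/K_4$, and put $\Delta_j=\Delta_{n,y}(T^jx)$. Then $\sum_{j<L}\Delta_j\lesssim nK_1^3$. Let $\cJ=\{0\le j<L:\Delta_j\le K_4^{-1/2}\}$. This set omits $O(nK_1^3K_4^{1/2})$ indices, and
\begin{equation}\label{eq:err}
\frac1L\sum_{j\in\cJ}(\Delta_j+ny)^2\lesssim\frac nLK_1^3K_4^{-1/2}+K_4^{-2}\lesssim K_4^{-4/3}.
\end{equation}
With $z=s+iy$, write
\[
A_L(x,z)=\frac1n\sum_{j\in\cJ}e^{izt_j(x)}A_n(T^jx,z)+\sum_kc_k\varphi(T^kx)e^{izt_k(x)} .
\]
Here $|c_k|\le1$. Unless $k\in[0,n)\cup[L,L+n)$, the coefficient $c_k$ equals $1/n$ times the number of omitted $j$ with $j\le k<j+n$. By \eqref{eq:type}, $\sum|c_k|^2\varphi(T^kx)^2\lesssim nK_1^3K_4^{1/2}$. So \eqref{eq:Pl} and Cauchy--Schwarz give
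\begin{equation}\label{eq:aq}
|a(x,s)|^2\le C\ell^4K_4\,q(s)+O_1(K_4^{-1/3}),\qquad q(s):=\frac1{Ln}\sum_{j\in\cJ}|A_n(T^jx,s+iy)|^2 .
\end{equation}
Below, $\cE$ denotes non-negative functions which are $O_1(K_4^{-4/3})$. We cover $\Sigma$ by adjacent intervals $W$ of length $\xi_0/2$.

\emph{Step 2 (the mass of $q$ on a window).} Choose $\delta_1\asymp\xi_0/m$ so that, for $s\in W$, the points $se^{\lambda v}$ with $|v|\le\delta_1$ cover $W$. Note that $\delta_1\le y$. By Lemma~\ref{lem:shear}(b) and \eqref{eq:err}, we may replace $A_n(T^jx,se^{\lambda v}+iy)$ by $A_n(T^jx+v,s+iy)$ at the cost of a term $\cE$. Using \eqref{eq:mult} and \eqref{eq:AR}, we obtain for $s\in W$
\[
\frac1{|W|}\int_Wq\lesssim\frac1{\delta_1}\int_{-\delta_1}^{\delta_1}q(se^{\lambda v})\,dv\lesssim\frac{K_1^2}{Ln\delta_1}\int_I|A_n(x',s+iy)|^2dx'+\cE(s)\lesssim K_4^2\sqrt m\,u_m(s)+\cE(s).
\]
The function $\bar u$ is the convolution of $u_m$ with a Poisson kernel of width $\asymp|W|$. So $\int_Wu_m\lesssim|W|\min_W\bar u$, and integrating over $s\in W$ gives
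\begin{equation}\label{eq:window}
\int_Wq\lesssim K_4^2\sqrt m\,|W|\min_W\bar u+\int_W\cE .
\end{equation}

\emph{Step 3 (few windows contain a peak).} By Lemma~\ref{lem:shear}(b) and \eqref{eq:err} again, $q\le2\tilde q+\cE$, where
\[
\tilde q(s)=\frac1{Lny}\sum_{j<L}\int_0^y|A_n(T^jx+v,se^{-\lambda v})|^2dv .
\]
By \eqref{eq:mult} and Proposition~\ref{prop:max},
\[
\sum_W|W|\sup_W\tilde q\lesssim\frac{K_1^2}{Lny}\,n^2\xi_0K_5^{-1/48}\lesssim\sqrt m\,K_5^{-1/48}.
\]
Call $W$ \emph{exceptional} if $\sup_W\tilde q>mK_4^{-2}\min_W\bar u$. The sum of $|W|\min_W\bar u$ over the exceptional windows is $O(K_4^2m^{-1/2}K_5^{-1/48})$. By \eqref{eq:window}, the integral of $q$ over their union is $O(K_4^4K_5^{-1/48}+K_4^{-4/3})$. On the other windows, $q\le2mK_4^{-2}\bar u+\cE$. Therefore
\[
q\le2mK_4^{-2}\bar u+O_1(K_4^{-4/3}),
\]
and the proposition follows from \eqref{eq:aq}.
\end{proof}

\subsection{Summability of the oscillation}
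\begin{prop}\label{prop:second}
If $m$ is regular and $n_*\le2^m/m^4$, then $H_m\lesssim\ell^{11}/(mK_1)$.
\end{prop}

\begin{proof}
We use the first bound in \eqref{eq:dil}. The range $|\kappa|>m^2y$ contributes $O(m^{-2})$. By Proposition~\ref{prop:first}, the range $K_1y<|\kappa|\le m^2y$ contributes $O(\ell^{11}/(mK_1))$.

Now let $|\kappa|\le K_1y$. We apply \eqref{eq:two} with $\delta\asymp K_1y/m$. By \eqref{eq:Delta}, the function $\Delta=\Delta_{L,\delta}$ has integral $O(\ell^5K_1/m)$. Put
\[
\cN=\{\Delta>1/K_2\},\qquad\epsilon=K_2^{-1/2},\qquad\text{so that}\quad|\cN|\lesssim\ell^5K_1K_2/m .
\]
Outside $\cN$ we use $\big||\tilde a|^2-|a|^2\big|\le\epsilon|a|^2+2\epsilon^{-1}|\tilde a-a|^2$ and $\Delta^2\le\Delta/K_2$. This gives
\[
\int_{I\setminus\cN}\hat w\,\big||\tilde a|^2-|a|^2\big|\,dx\le\epsilon u_m+O_1\big(\ell^9K_1K_2^{-1/2}/m\big).
\]
On $\cN$ we use Proposition~\ref{prop:deloc}:
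\[
\int_\cN\hat w\,(|a|^2+|\tilde a|^2)\,dx\le\ell^2|\cN|\frac m{K_3}(\bar u+\bar u^\kappa)+O_1\big(\ell^2|\cN|/K_3\big).
\]
Here $\ell^2|\cN|m/K_3\le\epsilon$, and $\|\bar u-u_m\|\lesssim\ell^{11}/m$ by Proposition~\ref{prop:first}. Altogether,
\[
|u_m^\kappa-u_m|\le2\epsilon(u_m+u_m^\kappa)+\cE',\qquad\cE'\ge0,\quad\|\cE'\|\lesssim K_2^{-1/3}/m .
\]
Distinguishing whether or not $|u^\kappa_m-u_m|\le2\cE'$, we get
\[
\big(\sqrt{u_m^\kappa}-\sqrt{u_m}\big)^2\le\frac{(u_m^\kappa-u_m)^2}{u_m^\kappa+u_m}\le4\epsilon|u_m^\kappa-u_m|+2\cE' .
\]
By Proposition~\ref{prop:first}, the right side is $O_1(K_2^{-1/3}/m)$.
\end{proof}

\section{Power singularities and final arguments}\label{sec:pow}

Let $f\in\Pow_\gamma$ and $n_*\le L$, and define $\dd$ as in Section~\ref{sec:log}. Then $|f^{(j)}|\lesssim\dd^{-\gamma-j}$ for $j\le2$. Put
\[
N=2^m,\qquad\epsilon=\gamma^2(1-\gamma)/40,\qquad q=\lceil N^{1-\epsilon}\rceil,\qquad\Theta=N^{1+3\gamma/4},\qquad\theta_k=S_kf' .
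\]
By (G2) and (G4), an orbit segment of length $n\le2L$ meets every interval of length $N^{o(1)}/n$, and it has at most $N^{o(1)}$ points in any interval of length $1/n$. Hence, for non-increasing $F\ge0$,
\begin{equation}\label{eq:sumF}
\sum_{k<n}F(\dd(T^kx))\le N^{o(1)}\Big(\sup F+n\int_0^1F\Big).
\end{equation}

\subsection{The shear is rarely small}
\begin{lem}\label{lem:return}
Let $B$ be the set of $x$ such that $|\theta_k(x)|\le\Theta$ for some $q\le k\le L$. Then $\int_B\varphi^2\lesssim N^{-\epsilon}$.
\end{lem}

\begin{proof}
Cut $I$ into cells at the multiples of $1/N$ and at the points $T^{-j}\beta_i$, $0\le j\le L$. Since $|J|\gtrsim1/L$, the interval $J$ meets at most $N^{1+o(1)}|J|$ cells. It is therefore enough to show that $|B\cap\mathcal C|\le N^{-1-2\epsilon+o(1)}$ for each open cell $\mathcal C$.

Let $q\le k\le L$. An orbit segment of length $q$ comes within $N^{o(1)}/q$ of the strongest singularity, on the required side. So on $\mathcal C$
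\[
\theta_k'=S_kf''\ge N^{-o(1)}q^{2+\gamma}-CL\ge N^{2+\gamma-3\epsilon}.
\]
Thus $\{x\in\mathcal C:|\theta_k(x)|\le2\Theta\}$ has measure at most $4\Theta N^{-2-\gamma+3\epsilon}$.

Put $M_k=\min(\Theta,\sup_{\mathcal C}|f'\circ T^k|)$. Since $|\mathcal C|\le1/N$ and $\Theta\le N^{1+\gamma}$, we have $M_k\lesssim\min(\Theta,\dd(T^kx)^{-1-\gamma})$ for any $x\in\mathcal C$. By \eqref{eq:sumF}, $\sum_{k\le L}M_k\le N^{1+o(1)}\Theta^{\gamma/(1+\gamma)}$. We can therefore split the integers in $[q,L]$ into at most $N^{1+o(1)}\Theta^{-1/(1+\gamma)}$ blocks $[k_0,k_1]$ with $\sum_{k_0\le k<k_1}M_k<\Theta$. Within a block, $|\theta_k-\theta_{k_0}|<\Theta$ on $\mathcal C$. So each point of $B\cap\mathcal C$ satisfies $|\theta_{k_0}|\le2\Theta$ for some block, and
\[
|B\cap\mathcal C|\le N^{-1-\gamma+3\epsilon+o(1)}\Theta^{\gamma/(1+\gamma)}=N^{-1+3\epsilon-\frac{\gamma^2}{4(1+\gamma)}+o(1)}\le N^{-1-2\epsilon+o(1)}.\qedhere
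\]
\end{proof}

\subsection{Horizontal averaging}
\begin{prop}\label{prop:pow}
If $f\in\Pow_\gamma$ and $n_*\le L$, then $H_m\lesssim m^{-10}$.
\end{prop}

\begin{proof}
Let $B_0$ be the set of $x$ such that $\dd(T^kx)<N^{-1-\epsilon}$ for some $0\le k\le L$. Then $|B_0|\le N^{-\epsilon+o(1)}$. Let $x\notin B_0$, $|v|\le v_0:=N^{-1-5\gamma/8}$ and $k<L$. Then $\varphi(T^k(x+v))=\varphi(T^kx)$. By Taylor's formula and \eqref{eq:sumF},
\[
|t_k(x+v)-t_k(x)-v\theta_k(x)|\le v_0^2N^{(1+\epsilon)(2+\gamma)+o(1)}\le N^{-\epsilon},\qquad y|v\theta_k(x)|\le N^{-\epsilon}.
\]
Define
\[
a_v(x,s)=\sqrt y\sum_{k<L}c_ke^{is(t_k(x)+v\theta_k(x))},\qquad c_k=(\varphi1_{I\setminus B})(T^kx)\,e^{-yt_k(x)} .
\]
For $x$ and $v$ as above, the frequencies $t_k+v\theta_k$ are $c_0/2$-separated. So \eqref{eq:Pl} gives $\int_\Sigma|a_v|^2ds\lesssim\ell^2$ and
\begin{equation}\label{eq:av}
\int_\Sigma|a(x+v,s)-a_v(x,s)|^2ds\lesssim\ell^2N^{-2\epsilon}+yS_L(\varphi^21_B)(x).
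\end{equation}
By Lemma~\ref{lem:return}, the right side has integral $O(\ell^2N^{-\epsilon})$ over $I$.

Choose an even Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\operatorname{supp}\widehat\phi\subset[-1,1]$. For $s\in\Sigma$ put
\[
V_x(s)=\int_\R s\Theta\,\phi(s\Theta v)\,|a_v(x,s)|^2dv=y\sum_{k,k'<L}c_kc_{k'}e^{is(t_k-t_{k'})}\,\widehat\phi\Big(\frac{\theta_k-\theta_{k'}}\Theta\Big).
\]
We claim that
\begin{equation}\label{eq:V}
u_m=\int_{I\setminus B_0}w(x)V_x\,dx+O_1(m^{-10}).
\end{equation}
In \eqref{eq:rep}, replace $x$ by $x+v$ and average against $s\Theta\phi(s\Theta v)\,dv$. Uniformly in $s\in\Sigma$, this kernel is $O(\Theta(1+\Theta|v|)^{-A})$ for every $A$. The range $|v|>v_0$ is negligible in both expressions, because $\Theta v_0=N^{\gamma/8}$ and $|a|,|a_v|\le N^{O(1)}$. For each fixed $|v|\le v_0$, we replace $w(x+v)$ by $w(x)$, discard $B_0$, and apply \eqref{eq:av}. Since $w$ is bounded in $L^p$ for some $p>1$, H\"older's inequality shows that each step costs $O_1(N^{-c})$. This proves \eqref{eq:V}.

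Suppose that $k'\ge k+q$ and $c_k\ne0$. Then $T^kx\notin B$, so $|\theta_{k'}(x)-\theta_k(x)|=|\theta_{k'-k}(T^kx)|>\Theta$. Hence only terms with $|k-k'|<q$ occur in $V_x$. For these terms and $x\notin B_0$, the bound \eqref{eq:sumF} gives
\[
|t_k-t_{k'}|\le N^{o(1)}\big(N^{\gamma(1+\epsilon)}+q\big)\le N^{1-\epsilon+o(1)}.
\]
As a function on $\R$,
\[
V_x(s)=y\int\phi(b)\Big|\sum_kc_ke^{ib\theta_k/\Theta}e^{ist_k}\Big|^2db .
\]
So $V_x$ is non-negative, and its integral over any unit interval is $O(\ell^2)$. Its frequencies are at most $N^{1-\epsilon+o(1)}$. Writing $V_x'$ as the convolution of $V_x$ with the derivative of a rescaled Schwartz function, we obtain $\|V_x'\|\lesssim N^{1-\epsilon/2}$. By \eqref{eq:V},
\[
\|u_m^\kappa-u_m\|\lesssim m^{-10}+|\kappa|N^{1-\epsilon/2}\qquad(|\kappa|\le1).
\]
The proposition follows from \eqref{eq:dil}.
\end{proof}

\subsection{Final arguments}
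\begin{proof}[Proof of Theorem~\ref{thm:sf}]
Assume that $T$ and its reflection satisfy Proposition~\ref{prop:good}. We verify the hypotheses of Theorem~\ref{thm:crit}. In case (ii) they follow from Proposition~\ref{prop:pow}. In case (i), Propositions~\ref{prop:first} and~\ref{prop:second} allow us to take $\epsilon_m'=C\ell^{10}/m$ and
\[
\epsilon_m=\frac{C\ell^{11}}{mK_1}\quad\text{for regular }m,\qquad\epsilon_m=\frac{C\ell^{10}}m\quad\text{otherwise}.
\]
This sequence is summable, by (G6) and because $K_1=\exp((\log m)^{1/20})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
The theorem follows from Theorem~\ref{thm:sf} and Lemma~\ref{lem:red}. For the corollary, take the open and dense set of \S\ref{sec:def}. If there is a saddle loop homologous to zero, every minimal component has non-empty boundary and hence non-zero asymmetry, so the theorem applies. If there is no such loop, the genus is at least two, the saddles are the only fixed points, and the typical flow is minimal. Its spectrum is purely singular by \cite[Theorem 1]{FKU}.
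\end{proof}

\section{Interval exchange transformations with many good scales}\label{sec:good}

We prove Proposition~\ref{prop:good} by Rauzy--Veech induction, for which we refer to \cite{Ve,Vi}. Diophantine conditions of a similar kind were introduced in \cite{Ul1}.

Almost every $T$ satisfies the Keane condition and is uniquely ergodic. Each stage of the induction gives an induced IET $T'$ on an interval $I'$, and a partition of $I$ into $d$ towers over the intervals exchanged by $T'$. Each $\beta_i$ with $i<d$ is the left endpoint of a floor. A path $\mathfrak p$ in the Rauzy diagram determines the simplex $\Delta_{\mathfrak p}$ of IETs whose induction starts with $\mathfrak p$. It also determines a matrix, whose entry $B_{ab}$ counts the passages of the new tower $b$ through the old tower $a$. Almost every $T$ follows every finite path in its Rauzy diagram infinitely often.

We need the following result of Avila, Gou\"ezel and Yoccoz, see \cite[\S4.1 and Theorem 4.7]{AGY}. It is stated there for neat, strongly positive loops, and every finite path can be extended to such a loop.

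\begin{thm}\label{thm:AGY}
Every finite path in a Rauzy diagram is contained in a loop $\mathfrak p_*$ with the following properties. The first return map of the normalized induction to $\Delta_{\mathfrak p_*}$ preserves a probability measure equivalent to Lebesgue measure. If $e^{-r}$ is the length of the inducing interval at the first return, then $e^{cr}$ is integrable for some $c>0$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
\emph{Step 1 (choice of a path).} Let $\mathfrak p_1$ be a path whose matrix is positive, with largest entry $C_1$. Let $T_0$ be a uniquely ergodic IET which satisfies the Keane condition and whose permutation is the end of $\mathfrak p_1$. Some initial segment of the path of $T_0$ has a positive matrix. So there is $R_0$ such that, for every IET $T'$ following this segment, each orbit segment of length $R_0$ visits all the exchanged intervals. Put $R_1=16C_1(R_0+1)$.

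By the Keane condition, there is $\sigma>0$ such that for every $T'$ near $T_0$, with endpoints $\beta'_a$, the distinct points of
\[
E=\{T'^j\beta_a':|j|\le R_1,\ a<d\}\cup\{|I'|\}
\]
are at least $\sigma|I'|$ apart. The simplices of the initial segments of the path of $T_0$ shrink to $T_0$. So there is an initial segment $\mathfrak p_2$ such that both properties hold throughout $\Delta_{\mathfrak p_2}$. Apply Theorem~\ref{thm:AGY} to $\mathfrak p_1\mathfrak p_2$.

\emph{Step 2 (good scales).} Consider the $l$-th occurrence of $\mathfrak p_*$ in the path of $T$, and the stage between $\mathfrak p_1$ and $\mathfrak p_2$ inside it. We call it stage $l$. If $h$ is the least height of a tower, then all heights lie in $[h,C_1h]$, and $1/(C_1h)\le|I'|\le1/h$. Let $n_l$ be the power of two with
\[
4C_1(R_0+1)h\le n_l<8C_1(R_0+1)h .
\]
These are the good scales.

Property (G3) holds for a subinterval of $I'$. All floors have length between $\sigma|I'|$ and $|I'|$. An orbit segment of length $n_l/4$ runs through $R_0$ consecutive complete columns, so it meets every floor. An orbit segment of length $n_l$ meets each floor at most $1+n_l/h$ times. This gives (G2).

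Since $2n_l\le R_1h$, the points $T^j\beta_i$ with $|j|\le2n_l$ lie in the columns above $E\cap I'$. These columns contain the left endpoints of all floors. So two consecutive points of their union with $\{1\}$ lie in the closure of one floor, and they are translates of two points of $E$. This gives (G1).

\emph{Step 3 (gaps).} The quantity $\log(n_{l+1}/n_l)$ differs by $O(1)$ from the value of $r$ at the $l$-th return. By Theorem~\ref{thm:AGY}, Birkhoff's theorem and monotone convergence, almost every $T$ satisfies
\begin{equation}\label{eq:DC}
\log n_l\asymp l,\qquad\sum_{l\ge2}\frac{(n_{l+1}/n_l)^c}{l(\log l)^2}<\infty .
\end{equation}
In particular $n_{l+1}/n_l\le l^{C}$ for large $l$, which gives (G4).

If $m$ is large and not regular, there is $l\asymp m$ with $n_{l+1}/n_l\ge K_1$ and $|m-\log_2n_l|\lesssim\log l$. Each $l$ accounts for $O(\log l)$ values of $m$. So the sum in (G6) is bounded by a constant times the sum of $(\log l)^{11}/l$ over these $l$. For such $l$, the number $(n_{l+1}/n_l)^c\ge K_1^c$ eventually exceeds $(\log l)^{13}$. The sum is therefore finite by \eqref{eq:DC}.

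\emph{Step 4 (discrepancy).} Let $l<l'$, and let $B$ be the matrix from stage $l$ to stage $l'$. It contains $\gtrsim l'-l$ disjoint factors equal to the positive matrix of $\mathfrak p_1$. By Birkhoff's contraction theorem, the image of the positive cone under $B$ has diameter $O(e^{-c(l'-l)})$ in the Hilbert metric.

Let $(\mathsf l_a)$ and $(h_a)$ be the lengths and heights at stage $l$, and let $(h_b')$ be the heights at stage $l'$. The vectors $(\mathsf l_a)_a$ and $(B_{ab}/h'_b)_a$ lie in the closure of this image, and both have scalar product $1$ with $(h_a)$. Hence
\[
B_{ab}=h_b'\,\mathsf l_a\big(1+O(e^{-c(l'-l)})\big).
\]
A column of the tower $b$ of stage $l'$ visits each floor of the tower $a$ of stage $l$ exactly $B_{ab}$ times. Approximate $J$ from inside and outside by floors of stage $l$, and an orbit segment by complete columns of stage $l'$. This gives
\[
S_k1_J=\big(k+O(n_{l'})\big)\big(|J|+O(1/n_l)\big)\big(1+O(e^{-c(l'-l)})\big).
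\]

Suppose that $k\le m2^m$ and $k|J|\ge Z$. By (G4) we can choose
\[
n_l\in[Z^{1/4}/|J|,\,Z^{1/3}/|J|],\qquad n_{l'}\in[kZ^{-1/3},\,kZ^{-1/4}] .
\]
Then $n_{l'}/n_l\ge Z^{1/3}$, so $l'-l\gtrsim\ell^2$ by (G4). Thus $S_k1_J=k|J|(1+O(m^{-10}))$. If $k|J|<Z$, then $S_k1_J\lesssim Z$. This is trivial for $k<Z$, and for $k\ge Z$ it follows by enlarging $J$ to length $Z/k$. This proves (G5).
\end{proof}

\end{document}
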